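\documentclass[10pt]{article}

\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.75in,9.5in},centering,letterpaper]{geometry}
\usepackage{booktabs}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calP}{\mathcal{P}}

\title{A proof of exponential decay in the two-dimensional quantum random-field Ising model via a surface tension analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The ``Imry--Ma effect'' is the destruction of long-range order in a two-dimensional magnet by an arbitrarily weak random field. For the classical nearest-neighbor Ising model the resulting correlations are known to decay exponentially. For quantum ground states only the qualitative effect has been established, which leaves room for a quantum critical point or a phase with power-law decay. We exclude both for the transverse-field Ising ferromagnet in a Gaussian longitudinal field. For every finite-range interaction, transverse field and disorder strength, the influence of the boundary almost surely decays exponentially, at a deterministic rate that is uniform in the temperature down to zero. We deduce that the ground state clusters exponentially and obeys an area law for its entanglement entropy. The proof combines a variational estimate of the surface tension, which does not use planarity, with an estimate of resonances in imaginary time.
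\end{abstract}

\section{Introduction}

The phases of a lattice system can be told apart by asking how strongly the state at one site depends on a boundary condition imposed at distance $L$. This influence stays positive in an ordered phase, typically decays like a power of $L$ at a critical point, and decays exponentially in a disordered phase. Imry and Ma \cite{IM} predicted that in two dimensions any amount of random field rules out the first alternative. Their argument does not decide between the other two.

Here we study this question for the quantum random-field Ising model, whose formal Hamiltonian is
\begin{equation}\label{eq:formal}
H=-\sum_{\{x,y\}}J_{xy}\sigma^{(3)}_x\sigma^{(3)}_y-\sum_x(h+\eps\eta_x)\sigma^{(3)}_x-\Gamma\sum_x\sigma^{(1)}_x,\qquad x,y\in\Z^2.
\end{equation}
The $\sigma^{(i)}_x$ are Pauli matrices, $J_{xy}\ge0$, and the $\eta_x$ are independent standard Gaussian variables. When $h=\eps=0$ the nearest-neighbor model has a quantum critical point, at which the ground state loses its order as $\Gamma$ increases. The case $\eps>0$ is a basic model for the competition between quenched disorder and tunneling \cite{Senthil,BSF}. We ask whether any critical behavior survives in it.

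The classical case $\Gamma=0$ has a long history. In \cite{AW} Aizenman and Wehr proved that the boundary influence tends to zero. Chatterjee \cite{Ch} obtained the rate $(\log\log L)^{-1/2}$, and Aizenman and Peled \cite{AP} obtained a power law for all finite-range ferromagnets by relating the influence to a surface tension. For nearest-neighbor interactions, exponential decay was proved by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}. Both proofs show that the paths along which the plus and minus states disagree are tortuous, and this step uses planarity. For general classical systems, bounds by inverse powers of $\log\log L$ are given in \cite{DHP}.

Much less is known when $\Gamma>0$. In \cite{AGL} Aizenman, Greenblatt and Lebowitz extended the Aizenman--Wehr theorem to quantum systems, including their ground states. Their result concerns the differentiability of the free energy and gives no rate. In \cite{CKP} Campanino, Klein and Perez proved almost sure exponential decay for a related model with a random transverse field, but only at weak coupling. To our knowledge no rate of decay has been proved for the ground state of (\ref{eq:formal}) outside perturbative regimes.

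There are two obstacles. First, the quantum model is equivalent to a classical model in three dimensions, so planar arguments are not available. Second, the disorder is constant in the third direction, imaginary time. A finite cluster with two nearly degenerate states can therefore remember its state for a very long time, and the usual finite-size criterion, which turns fast power-law decay into exponential decay, breaks down at zero temperature. The goal of this work is to overcome both obstacles for all values of the parameters.

Our strategy is to treat space and time separately and then to combine the two estimates. In space we use the surface tension of \cite{AP}, and show that it is asymptotically negligible compared with the bound given there. As in \cite{DX}, we follow the disagreement that survives a monotone change of the field. The mechanism by which we remove it is close to Binder's heuristic \cite{Binder} that interfaces gain energy on every scale. To make that mechanism rigorous we represent the free energy as the maximum of a local supermodular functional. The underlying observation, that entropy behaves well under maxima and minima in a sequential coupling, appears in the proof of the four functions theorem in \cite{GRST}. In time we prove an analog of the Wegner estimate \cite{Wegner}. The final iteration, and the form of our probability bound, resemble the bootstrap multiscale analysis of \cite{GK}.

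The same estimates bear on entanglement. In \cite{GOS} mixing properties of a space-time measure were used to bound the entanglement of the quantum Ising chain. We show that in our model the mean entanglement entropy of any set is at most proportional to its perimeter. No spectral gap is assumed, and because of rare resonant clusters none is expected.

\section{Set-up and statement of main results}\label{sec:setup}

\subsection{The model}

Let $|x|$ be the maximum norm on $\Z^2$, let $\Lambda_r(x)=\{y:|y-x|\le r\}$, and write $\Lambda_r=\Lambda_r(0)$. Fix $\eps>0$, $M\ge1$ and an integer $R\ge1$. We call a family of coefficients \emph{admissible} if
\begin{equation}\label{eq:adm}
0\le J_{xy}=J_{yx}\le M,\qquad J_{xy}=0\ \text{ unless }\ 0<|x-y|\le R,\qquad |h_x|\le M,\qquad M^{-1}\le\Gamma_x\le M.
\end{equation}
No translation invariance is required. For $U\subset\Z^2$, let $\partial U$ be the set of sites outside $U$ within distance $R$ of $U$. Constants $c,C>0$ depend only on $\eps,M,R$ and on their subscripts, and may change from line to line. The symbols $\PP$ and $\E$ refer to the independent standard Gaussian variables $\eta_x$.

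For a finite set $\Omega\subset\Z^2$ and a boundary condition $\omega\in\{\pm1\}^{\Z^2\setminus\Omega}$, define
\[
H^\omega_\Omega=-D^\omega_\Omega(\sigma^{(3)})-\sum_{x\in\Omega}\Gamma_x\sigma^{(1)}_x,\qquad
D^\omega_\Omega(\sigma)=\sum_{\{x,y\}\cap\Omega\ne\emptyset}J_{xy}\sigma_x\sigma_y+\sum_{x\in\Omega}(h_x+\eps\eta_x)\sigma_x,
\]
where $\sigma_y=\omega_y$ for $y\notin\Omega$. Let $\langle\cdot\rangle^\omega_\Omega$ be the Gibbs state at inverse temperature $\beta\in(0,\infty]$. For $\beta=\infty$ this is the ground state, which by the Perron--Frobenius theorem is unique and has strictly positive coordinates in the $\sigma^{(3)}$ basis. The \emph{boundary influence} is
\begin{equation}\label{eq:d}
d^\Omega_x=\langle\sigma^{(3)}_x\rangle^+_\Omega-\langle\sigma^{(3)}_x\rangle^-_\Omega .
\end{equation}

\subsection{The space-time representation}\label{sec:trotter}

Let $N\ge1$ and $\beta N\ge3$ be integers, and let $\T=(N^{-1}\Z)/(\beta\Z)$. Let $\mu^\omega_\Omega$ be the ferromagnetic Ising measure on $\{\pm1\}^{\Omega\times\T}$ with weight
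\begin{equation}\label{eq:weight}
\exp\Big(\frac1N\sum_{t\in\T}D^\omega_\Omega(\sigma_{\cdot,t})+\sum_{x\in\Omega}\sum_{t\in\T}K_x\sigma_{x,t}\sigma_{x,t+1/N}\Big),\qquad \rme^{-2K_x}=\tanh(\Gamma_x/N).
\end{equation}
By the Lie--Trotter formula, as $N\to\infty$ at fixed rational $\beta$ the law of $\sigma_{\cdot,0}$ converges to the law of $\sigma^{(3)}$ in the state $\langle\cdot\rangle^\omega_\Omega$. We use the same symbol $d^\Omega_x$ for $\mu^+_\Omega(\sigma_{x,0})-\mu^-_\Omega(\sigma_{x,0})$, and we set
\[
m(L)=\sup\E\, d^{\Lambda_L}_0,
\]
where the supremum runs over all space-time models with admissible coefficients, all $N$ and all $\beta$.

We will often use the following consequence of the FKG inequality \cite{FKG}, to which we refer as \emph{monotonicity}. For a ferromagnetic Ising measure, the conditional law given the spins on any set is stochastically increasing in those spins and in the external fields. In particular, if $P\subset\Omega$, then the law of the spins in $P\times\T$, given any of the other spins, lies between $\mu^-_P$ and $\mu^+_P$. Hence $0\le d^\Omega_x\le d^P_x\le2$ for $x\in P$.

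Finally, let $F^\omega_\Omega(\eta)$ be $\beta^{-1}$ times the logarithm of the sum of the weights (\ref{eq:weight}). Then
\begin{equation}\label{eq:G}
G_\Omega:=F^+_\Omega-F^-_\Omega\qquad\text{satisfies}\qquad \frac{\partial G_\Omega}{\partial\eta_x}=\eps\, d^\Omega_x\ge0 .
\end{equation}

\subsection{Statement of the main results}

\begin{Theorem}\label{thm:decay}
There is $c>0$, and for every $\zeta\in(0,1)$ there is $C_\zeta$, such that for all admissible coefficients, all $\beta\in(0,\infty]$ and all $L\ge1$, the quantum model satisfies
\begin{equation}\label{eq:main}
\PP\big(d^{\Lambda_L}_0>\rme^{-cL}\big)\le C_\zeta\,\rme^{-L^\zeta}.
\end{equation}
In particular, for each $\beta$, almost surely $d^{\Lambda_L}_0\le\rme^{-cL}$ for all large $L$. Moreover $\E\,d^{\Lambda_L}_0\le C_\zeta\,\rme^{-L^\zeta}$.
\end{Theorem}

The second result concerns arbitrary observables in the ground state. For $A\subset\Omega$, let $\mathcal S^\omega_\Omega(A)$ be the von Neumann entropy of the restriction to $A$ of the ground state of $H^\omega_\Omega$. Let $\mathrm{Per}(A)$ be the number of nearest-neighbor edges of $\Z^2$ with exactly one endpoint in $A$.

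\begin{Theorem}\label{thm:ground}
Let $\beta=\infty$ and let the coefficients be admissible.
\begin{enumerate}
\item[(i)] Almost surely, as $\Omega\uparrow\Z^2$ the states $\langle\cdot\rangle^\omega_\Omega$ converge on local observables to a state $\langle\cdot\rangle$ that depends neither on the sequence of domains nor on the boundary conditions. If $|x-y|>5r$, then with probability at least $1-C_\zeta\rme^{-r^\zeta}$,
\[
|\langle OO'\rangle-\langle O\rangle\langle O'\rangle|\le C\rme^{-cr}\|O\|\,\|O'\|
\]
for all observables $O$ supported in $\Lambda_r(x)$ and $O'$ supported in $\Lambda_r(y)$.
\item[(ii)] For all finite $\Omega$, all $\omega$ and all $A\subset\Omega$, we have $\E\,\mathcal S^\omega_\Omega(A)\le C\,\mathrm{Per}(A)$.
\end{enumerate}
\end{Theorem}

\subsection{Consequences for the phase diagram}

Suppose that $\Lambda_r(x)\subset\Omega$ and $|x-y|>r$. Conditioning on the spins outside $\Lambda_r(x)\times\T$ shows that the covariance of $\sigma^{(3)}_x$ and $\sigma^{(3)}_y$ is at most $d_x^{\Lambda_r(x)}$ in absolute value. Theorem~\ref{thm:decay} therefore bounds the almost sure correlation length by $1/c$. Every translation-invariant finite-range model (\ref{eq:formal}) with $\Gamma>0$ is admissible for suitable $M$ and $R$. Thus, for any $\eps>0$, its correlation length is bounded uniformly in the temperature and locally uniformly in $(\Gamma,h)$. There is neither a critical point nor a power-law phase. The class (\ref{eq:adm}) also contains slabs $\Z^2\times\{1,\dots,k\}$, through the map $(x_1,x_2,j)\mapsto(kx_1+j,x_2)$.

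\section{The boundary influence}\label{sec:proofs}

In this section we deduce both theorems from the following estimate.

\begin{Proposition}\label{prop:main}
The bound (\ref{eq:main}) holds for the space-time models (\ref{eq:weight}), with constants independent of $N$ and $\beta$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
For each $\eta$, the influence in the quantum model is a limit of influences in space-time models when $\beta$ is rational, and it is continuous in $\beta\in(0,\infty]$. By Fatou's lemma (\ref{eq:main}) passes to these limits. The other statements follow from the Borel--Cantelli lemma and from $d^{\Lambda_L}_0\le2$.
\end{proof}

To handle observables that are not diagonal, we approximate the ground state vector locally. Let $\nu$ and $\nu^+_P$ be the laws of $\sigma^{(3)}$ in the ground states of $H^\omega_\Omega$ and $H^+_P$. The ground state vector of $H^\omega_\Omega$ is $\sqrt\nu$.

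\begin{Lemma}\label{lem:local}
Let $\beta=\infty$, $S\subset P\subset\Omega$ and $S'\subset\Omega\setminus S$. Define two unit vectors, as functions of the spins in $S\cup S'$, by
\[
\Psi=\sqrt{\nu(\sigma_{S'})\,\nu(\sigma_S\mid\sigma_{S'})},\qquad \Psi_P=\sqrt{\nu(\sigma_{S'})\,\nu^+_P(\sigma_S\mid\sigma_{S'\cap P})}.
\]
Then $\|\Psi-\Psi_P\|^2\le\sum_{x\in S}d^P_x$.
\end{Lemma}

\begin{proof}
It suffices to prove this for the laws of $\sigma_{\cdot,0}$ in the space-time models and then let $N\to\infty$ and $\beta\to\infty$. Since $(\sqrt a-\sqrt b)^2\le|a-b|$, the left side is at most twice the mean total variation distance between the two conditional laws of $\sigma_S$.

Let $\varphi^\pm_x$ be the conditional expectation of $\sigma_{x,0}$ under $\mu^\pm_P$, given the spins in $(S'\cap P)\times\{0\}$. By monotonicity, the conditional law of $\sigma_S$ under $\mu^\omega_\Omega$ lies between those under $\mu^-_P$ and $\mu^+_P$. The total variation distance is thus at most $\frac12\sum_{x\in S}(\varphi^+_x-\varphi^-_x)$. The functions $\varphi_x^\pm$ are increasing, so
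\[
\mu^\omega_\Omega(\varphi^+_x-\varphi^-_x)\le\mu^+_P(\varphi^+_x)-\mu^-_P(\varphi^-_x)=d^P_x.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ground}]
(i) Put $\delta(x,r)=\sum_{z\in\Lambda_{2r}(x)}d_z^{\Lambda_r(z)}$. By Theorem~\ref{thm:decay}, $\delta(x,r)\le C\rme^{-cr}$ outside an event of probability at most $C_\zeta\rme^{-r^\zeta}$. Let $\Omega\supset\Lambda_{3r}(x)$, and apply Lemma~\ref{lem:local} with $S=\Lambda_r(x)$, $P=\Lambda_{2r}(x)$ and $S'=\Omega\setminus S$.

Given $O$ supported in $S$ with $\|O\|\le1$, let $g(\sigma_{P\setminus S})$ be its expectation in the vector $\sqrt{\nu^+_P(\,\cdot\mid\sigma_{P\setminus S})}$. Then $|g|\le1$, and $g$ does not depend on $\Omega$ or $\omega$. If $O'$ acts outside $P$, then $OO'$ and $gO'$ have the same expectation in $\Psi_P$. Consequently
\begin{equation}\label{eq:replace}
|\langle(O-g)O'\rangle^\omega_\Omega|\le4\|O'\|\sqrt{\delta(x,r)} .
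\end{equation}
By monotonicity, the law of $\sigma_P$ under $\nu$, conditioned on any spins outside $\Lambda_{3r}(x)$, is within total variation distance $\delta(x,r)$ of its law under $\nu^+_{\Lambda_{3r}(x)}$.

Taking $O'=1$, we see that $\langle O\rangle^\omega_\Omega$ varies by at most $C\sqrt{\delta(x,r)}$ over all $\Omega\supset\Lambda_{3r}(x)$ and all $\omega$. Since $\delta(0,r)\to0$ almost surely, the limit state exists. If $|x-y|>5r$, we use (\ref{eq:replace}) to replace $O$ by $g$, and then $O'$ by the analogous function $g'$. The latter depends only on spins outside $\Lambda_{3r}(x)$. Hence the covariance of $O$ and $O'$ is at most $C(\sqrt{\delta(x,r)}+\sqrt{\delta(y,r)})\|O\|\|O'\|$.

(ii) Absorb $\omega$ into the fields $h_x$ and set all couplings between $\Omega$ and its complement to zero. The new coefficients are admissible with a larger $M$. Since the spins outside $\Omega$ are now decoupled, Lemma~\ref{lem:local} applies even to boxes $P$ that are not contained in $\Omega$.

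Write $A=\{x_1,\dots,x_n\}$ and $A'=\Omega\setminus A$. Let $\psi_k$ be the square root of the marginal of $\nu$ on $A'\cup\{x_1,\dots,x_k\}$, with the remaining spins of $A$ set to $+1$. For a unit vector $\psi$, let $\mathcal S(\psi)$ be the entropy of its restriction to $A'$. Then $\mathcal S(\psi_0)=0$ and $\mathcal S(\psi_n)=\mathcal S^\omega_\Omega(A)$.

Fix $k$ and put $x=x_k$. Let $\phi_r$ be the vector $\Psi_P$ of Lemma~\ref{lem:local} for $S=\{x\}$, $S'=A'\cup\{x_1,\dots,x_{k-1}\}$ and $P=\Lambda_r(x)$, again with the remaining spins set to $+1$. It is obtained from $\psi_{k-1}$ by rotating the spin at $x$ through an angle that depends on $\sigma_{S'\cap P}$, which is a unitary operation supported in $P$. Thus $\mathcal S(\phi_r)=\mathcal S(\psi_{k-1})$ if $\Lambda_r(x)\subset A$, while $\phi_r=\psi_k$ for large $r$. Moreover $\phi_r$ and $\phi_{r+1}$ have the same restriction to $A'\setminus\Lambda_{r+1}(x)$. So $\mathcal S(\phi_{r+1})-\mathcal S(\phi_r)$ is a difference of conditional entropies of $A'\cap\Lambda_{r+1}(x)$ given $A'\setminus\Lambda_{r+1}(x)$.

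The Alicki--Fannes inequality \cite{AF} states that if two states on $\mathcal H_1\otimes\mathcal H_2$ are at trace-norm distance $u<1$, then their conditional entropies of the first factor given the second differ by at most $4u\log\dim\mathcal H_1+2\,\mathrm{Ent}(u)$. Here $\mathrm{Ent}(u)=-u\log u-(1-u)\log(1-u)$. For $u\ge1$ the difference is trivially at most $2\log\dim\mathcal H_1$. In our case $u\le4(d_x^{\Lambda_r(x)})^{1/2}$ by Lemma~\ref{lem:local}, and therefore
\[
|\mathcal S(\phi_{r+1})-\mathcal S(\phi_r)|\le C(r+1)^2\big(d_x^{\Lambda_r(x)}\big)^{1/4}.
\]
Summing over $r$ and $k$ and using Theorem~\ref{thm:decay}, we obtain
\[
\E\,\mathcal S^\omega_\Omega(A)\le C\sum_{x\in A}\mathrm{dist}(x,\Z^2\setminus A)^{-3}\le C\,\mathrm{Per}(A).\qedhere
\]
\end{proof}

\subsection{Overview and formal scaling}\label{sec:overview}

Before proving Proposition~\ref{prop:main} we describe the scaling behind it. Nothing in this subsection is used later.

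Let $T$ be the free energy cost of an interface between the plus and minus states in an annulus of size $\ell$, and write $m=m(\ell)$. Joining the two states along a fixed contour gives $\E T\lesssim\ell m$, while the Aizenman--Wehr argument gives $m(7\ell)\lesssim\E T/\ell$. These bounds balance exactly. Any improvement to $\E T=o(\ell m)$ therefore yields decay faster than every power.

Consider the cost per unit length of an interface confined to an $ns\times s$ rectangle, with $n$ large. Up to end effects this cost decreases with $s$, and it lies between $0$ and $Cm$. So at some scale, tripling the rectangle gains almost nothing. At that scale an interface in the top third and an interface in the bottom third are both optimal, up to an error of order $sm$.

Now raise the field on the middle third by $n^{-1/2}s^{-1}$, which is an ordinary Gaussian fluctuation. If the disagreement in the middle third persisted, this would favor one of the two interfaces by $\sqrt n\,sm\gg sm$. But they must remain nearly tied. Hence only a fraction $n^{-1/2}$ of the disagreement persists. The shift costs $n^{-1/2}m$ per unit length, and so does cutting what is left.

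To reach exponential decay we need a linear inequality $d_x\le\frac12\max_yd_y$, with $y$ ranging over a box around $x$. The ratio of these influences is roughly the influence across the box multiplied by the time for which the box remembers its state. The Aizenman--Wehr argument, applied in the time direction, shows that this memory time is polynomial in the size of the box with high probability. The superpolynomial spatial decay then dominates.

\section{Rigorous analysis of the boundary influence}\label{sec:rigorous}

Throughout this section we work with the space-time models (\ref{eq:weight}). All constants are independent of $N$ and $\beta$. The main symbols are listed in Appendix~\ref{app:notation}.

\subsection{Space variables}\label{sec:space}

The purpose of this subsection is to prove the following bound.

\begin{Proposition}\label{prop:space}
For every $k$ there is $C_k$ such that $m(L)\le C_kL^{-k}$ for all $L\ge1$.
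\end{Proposition}

Let $I$ and $\Lambda$ be finite sets with $I\cup\partial I\subset\Lambda$, and let $\Omega=\Lambda\setminus I$. Write $F^{ab}$ for the free energy of $\Omega$ with the sign $a$ outside $\Lambda$ and the sign $b$ on $I$. As in \cite{AP}, the surface tension is
\[
T=T(I,\Lambda)=F^{++}+F^{--}-F^{+-}-F^{-+}.
\]

\begin{Lemma}\label{lem:AW}
We have $\eps\sum_{x\in I}\E\,d^\Lambda_x\le|I|^{1/2}\,\E T$.
\end{Lemma}

\begin{proof}
The function $G_\Lambda$ is increasing in $\eta$. It tends to $F^{+\pm}-F^{-\pm}$ as the fields on $I$ tend to $\pm\infty$. So $\widetilde G=G_\Lambda-F^{+-}+F^{--}$ lies in $[0,T]$. The $F^{ab}$ do not depend on the fields on $I$. By (\ref{eq:G}) and Gaussian integration by parts, the left side of the claimed inequality equals $\E(\widetilde G\sum_{x\in I}\eta_x)$, which is at most $\E T\cdot\E|\sum_{x\in I}\eta_x|$.
\end{proof}

We next give a variational formula for the free energy of $\Omega$. Enumerate the points $i$ of $\Omega\times\T$, and let $\xi_i$ be independent uniform variables on $[0,1]$. A \emph{profile} $Z$ consists of a boundary condition $\omega$ and of measurable functions $p_i=p_i(\xi_1,\dots,\xi_{i-1})\in[0,1]$. It determines spins by the rule $Z_i=1$ if $\xi_i\le p_i$ and $Z_i=-1$ otherwise. We write $Z_x=(Z_{x,t})_{t\in\T}$, with $Z_x\equiv\omega_x$ for $x\notin\Omega$.

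Profiles are ordered pointwise, and $Z\vee Z'$ and $Z\wedge Z'$ are obtained by taking the maximum and the minimum of the $p_i$ and of the boundary conditions. We may also splice profiles, by using one on a set of spatial sites and another on its complement.

Let $[\,\cdot\,]$ denote the average over $t\in\T$ and over $\xi$. The \emph{value} of a profile is
\begin{equation}\label{eq:value}
V_\eta(Z)=\sum_{x\in\Omega}\Big((h_x+\eps\eta_x)[Z_x]+NK_x[Z_{x,t}Z_{x,t+1/N}]+N[\mathrm{Ent}(p_{x,t})]\Big)+\sum_{\{x,y\}\cap\Omega\ne\emptyset}J_{xy}[Z_xZ_y].
\end{equation}
It is a sum of \emph{site terms} and \emph{edge terms}. For $B\subset\Omega$, let $V^B_\eta$ be the sum of those terms that involve a site of $B$. The \emph{deficit} of $Z$ is $\Delta(Z)=F^\omega_\Omega(\eta)-V_\eta(Z)$.

\begin{Lemma}\label{lem:profiles}
Profiles have the following properties.
\begin{enumerate}
\item[(a)] Deficits are nonnegative. There are profiles $X^\omega(\eta)$ of zero deficit that are increasing in $\omega$ and $\eta$ and satisfy $[X^+_x-X^-_x]=d^\Omega_x$.
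\item[(b)] If $\eta\le\eta'$, then
\[
V^B_\eta(Z\wedge Z')+V^B_{\eta'}(Z\vee Z')\ge V^B_\eta(Z)+V^B_{\eta'}(Z')+\eps\sum_{x\in B}(\eta'_x-\eta_x)[(Z_x-Z'_x)_+].
\]
In particular $\Delta(Z\wedge Z')+\Delta(Z\vee Z')\le\Delta(Z)+\Delta(Z')$ whenever the two boundary conditions are ordered.
\item[(c)] Let $Z\ge Z'$ have the boundary conditions $+$ and $-$ respectively. If $I\subset U$ and $U\cup\partial U\subset\Lambda$, then
\[
T\le\Delta(Z)+\Delta(Z')+C\sum_{x\in\partial U}[Z_x-Z'_x].
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $p^*_i$ be the probability under $\mu^\omega_\Omega$ that $\sigma_i=1$, given that $\sigma_j=Z_j$ for $j<i$. Write $\log\mu^\omega_\Omega(\sigma=Z)$ as a sum of logarithms of conditional probabilities and average over $\xi$. This shows that $\beta\Delta(Z)$ is the mean of
\[
\sum_i\Big(p_i\log\frac{p_i}{p_i^*}+(1-p_i)\log\frac{1-p_i}{1-p^*_i}\Big)\ge0.
\]
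Define $X^\omega(\eta)$ recursively by $p_i=p^*_i$. It has law $\mu^\omega_\Omega$ and zero deficit. By monotonicity and induction on $i$, it is increasing in $\omega$ and $\eta$.

(b) The sum of the entropy terms is unchanged, because $\{p\wedge p',p\vee p'\}=\{p,p'\}$. The sum of the quadratic terms does not decrease, because $(a\wedge a')(b\wedge b')+(a\vee a')(b\vee b')\ge ab+a'b'$. The linear terms change by exactly the last sum.

(c) Exchange $Z$ and $Z'$ on $U$. This gives two profiles with the boundary conditions of $F^{+-}$ and $F^{-+}$. The sum of their values is
\[
V_\eta(Z)+V_\eta(Z')-\sum_{x\in U,\,y\notin U}J_{xy}[(Z_x-Z'_x)(Z_y-Z'_y)],
\]
and by (a) it is at most $F^{+-}+F^{-+}$.
\end{proof}

We now localize the surface tension. Fix an integer $n\ge20$. A \emph{block} of height $s$ is a rectangle $B$ of $ns\times s$ sites with $B\cup\partial B\subset\Omega$. Let $\calP^\uparrow(B)$ be the set of profiles $Z$ with $X^-\le Z\le X^+$ that equal $X^+$ at all sites higher than the top of $B$, and equal $X^-$ at all other sites outside $B$. Define $\calP^\downarrow(B)$ in the same way, with $X^+$ and $X^-$ exchanged in the conditions outside $B$. Put
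\begin{equation}\label{eq:kappa}
\kappa(B)=V^B_\eta(X^+)+V^B_\eta(X^-)-\sup_{\calP^\uparrow(B)}V^B_\eta-\sup_{\calP^\downarrow(B)}V^B_\eta .
\end{equation}
This is measurable in $\eta$, since the value is continuous on the separable space of families $(p_i)$ with the $\mathrm L^1$ norm. Moreover
\begin{equation}\label{eq:kappabound}
0\le\kappa(B)\le C\sum_{x\text{ in the top $R$ lines of }B}d^\Omega_x .
\end{equation}
For the lower bound, let $Z\in\calP^\uparrow(B)$ and $Z'\in\calP^\downarrow(B)$. Outside $B$ the profiles $Z\vee Z'$ and $Z\wedge Z'$ agree with the maximizers $X^+$ and $X^-$, so Lemma~\ref{lem:profiles}(a,b) applies. For the upper bound, take $Z=X^-$ and $Z'=X^+$ on $B$.

A block $B$ of height $3s$ splits into nine blocks of height $s$. We call the three top ones and the three bottom ones its \emph{children}, and we write $B^\circ$ for the middle third. The \emph{seam} of $B$ consists of the sites of $B\cup\partial B$ within distance $R$ of one of the four vertical lines that bound the nine blocks. If $s\ge R$, the seam has at most $Cs$ sites, with $C$ independent of $n$. Finally we set
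\begin{equation}\label{eq:f}
f_B=\frac{\mathbf 1_{B^\circ}}{\sqrt n\,s},\qquad\text{so that}\qquad\sum_xf_B(x)^2=3 .
\end{equation}

\begin{Lemma}\label{lem:tie}
There is a constant $C_*$, independent of $n$, such that for every block $B$ of height $3s\ge3R$ the quantity
\[
\gamma(B;\eta)=\sum_{B'\text{ child of }B}\kappa(B')-2\kappa(B)+C_*\sum_{x\text{ in the seam of }B}d^\Omega_x
\]
is nonnegative and satisfies
\begin{equation}\label{eq:tie}
\sum_{x\in B^\circ}\big[(X^+_x(\eta)-X^-_x(\eta+f_B))_+\big]\le\frac{\sqrt n\,s}{\eps}\big(\gamma(B;\eta)+\gamma(B;\eta+f_B)\big).
\end{equation}
\end{Lemma}

\begin{proof}
We argue as if the suprema in (\ref{eq:kappa}) were attained. In general one uses profiles within $u$ of the suprema and lets $u\to0$.

For a pair $(Z,Z')$ of profiles between $X^-$ and $X^+$, and a term $v$ of (\ref{eq:value}), call $v(X^+)+v(X^-)-v(Z)-v(Z')$ the \emph{cost} of that term. The cost vanishes if the pair equals $(X^+,X^-)$ at all sites of the term, or equals $(X^-,X^+)$ at all of them. The cost of an edge term $\{x,y\}$ is always at most $2M(d^\Omega_x+d^\Omega_y)$ in absolute value. The number $\kappa(B)$ is the least total cost of the terms involving $B$, over pairs in $\calP^\uparrow(B)\times\calP^\downarrow(B)$.

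We build two such pairs for $B$. The first uses the optimal pairs on the three bottom children and equals $(X^+,X^-)$ on the rest of $B$. The second uses the optimal pairs on the three top children and equals $(X^-,X^+)$ on the rest of $B$. In either case, consider a site term, or an edge term that crosses none of the four vertical lines. If it involves one of the three children used, it has the same cost as in the problem for that child. Otherwise its cost is zero. The edges that cross a vertical line have both endpoints in the seam.

Hence, for a suitable $C_*$, the total costs of the two pairs add up to at most $2\kappa(B)+\gamma(B;\eta)$. Each of them is at least $\kappa(B)$. It follows that $\gamma\ge0$, and that the first components $Z^{\mathrm{bot}}$ and $Z^{\mathrm{top}}$ of the two pairs both maximize $V^B_\eta$ over $\calP^\uparrow(B)$ up to an error $\gamma(B;\eta)$. On $B^\circ$ we have $Z^{\mathrm{bot}}=X^+$ and $Z^{\mathrm{top}}=X^-$.

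Now let $Z$ be $Z^{\mathrm{bot}}$ for the field $\eta$, and let $Z'$ be $Z^{\mathrm{top}}$ for the field $\eta'=\eta+f_B$. Since $X^\pm(\eta)\le X^\pm(\eta')$, we have $Z\le Z'$ outside $B$. For the same reason $Z\wedge Z'$ belongs to $\calP^\uparrow(B)$ for $\eta$, and $Z\vee Z'$ belongs to $\calP^\uparrow(B)$ for $\eta'$. Lemma~\ref{lem:profiles}(b) then gives
\[
\eps\sum_xf_B(x)[(Z_x-Z'_x)_+]\le\gamma(B;\eta)+\gamma(B;\eta'),
\]
which is (\ref{eq:tie}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:space}]
Suppose first that the admissible coefficients are random, stationary under translations, and independent of $\eta$. Include them in $\E$, and put $\bar m(\ell)=\E\,d^{\Lambda_\ell}_0$. We will show that
\begin{equation}\label{eq:step}
\bar m(7\ell)\le Cn^{-1/2}\,\bar m(\ell)\qquad\text{for all integers }\ell\ge Rn3^n,
\end{equation}
where $C$ depends neither on $n$ nor on the law of the coefficients. Take $I=\Lambda_\ell$ and $\Lambda=\Lambda_{6\ell}$, and abbreviate $\bar m=\bar m(\ell)$.

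\emph{Choice of a scale.} Choose an integer $s_0\ge R$ with $8\ell\le n3^ns_0\le9\ell$. Place a block of height $3^ns_0$ so that it is centered horizontally and its bottom is at height $3\ell$. Every site $x$ within distance $R$ of this block has $\Lambda_\ell(x)\subset\Omega$, and hence $\E\,d^\Omega_x\le\bar m$.

Call this block the \emph{row} of level $n$. The rows of level $k-1$ are the top and bottom thirds of the rows of level $k$. A row of level $k$ is tiled by $3^{n-k}$ blocks of height $3^ks_0$. Let $a_k$ be the average, over the rows of level $k$, of the sum of $\E\,\kappa(B)$ over the blocks in the row. By (\ref{eq:kappabound}) we have $0\le a_k\le C\ell\bar m$. So there is $k\in\{1,\dots,n\}$ with $a_{k-1}-a_k\le C\ell\bar m/n$.

The average of $\sum_B\E\,\gamma(B;\eta)$ over the rows of this level is at most $2(a_{k-1}-a_k)+C3^ns_0\bar m$. We can therefore fix one row for which
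\begin{equation}\label{eq:row}
\sum_{B}\E\,\gamma(B;\eta)\le C\ell\bar m/n .
\end{equation}
Denote its height by $3s$.

\emph{Shifting the field.} For each block $B$ in this row, put $(\eta_B,\eta_B')=(\eta,\eta+f_B)$ if $f_B\cdot\eta\le0$, and $(\eta_B,\eta_B')=(\eta-f_B,\eta)$ otherwise. For any function $\Phi\ge0$ and $u\in[0,1]$, a Gaussian change of variables and (\ref{eq:f}) give
\[
\E\big(\mathbf 1_{\{f_B\cdot\eta\le0\}}\Phi(\eta+uf_B)\big)=\E\big(\mathbf 1_{\{f_B\cdot\eta\le3u\}}\,\rme^{uf_B\cdot\eta-3u^2/2}\,\Phi(\eta)\big)\le\rme^{3/2}\,\E\Phi(\eta).
\]
The other case is symmetric, so $\E\Phi(\eta_B+uf_B)\le2\rme^{3/2}\,\E\Phi(\eta)$. Define
\[
g_B=G_\Omega(\eta'_B)-G_\Omega(\eta_B),\qquad b_x=\big[(X^+_x(\eta_B)-X^-_x(\eta_B'))_+\big]\quad\text{for }x\in B^\circ .
\]
We estimate $g_B$ by integrating (\ref{eq:G}) along the segment from $\eta_B$ to $\eta'_B$, and $b_x$ by (\ref{eq:tie}) and (\ref{eq:row}). The middle third of the row has at most $9\ell s$ sites, so
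\[
\sum_B\E g_B\le Cn^{-1/2}\ell\bar m,\qquad \sum_B\sum_{x\in B^\circ}\E b_x\le Cn^{-1/2}s\,\ell\bar m .
\]
The middle third contains at least $s/(2R)$ disjoint horizontal bands of height $R$. On one of them, $\sum_x\E b_x\le Cn^{-1/2}\ell\bar m$.

Repeat the construction on the other three sides of $I$, with the geometry rotated. The four bands enclose a rectangle $U\supset I$ and cover $\partial U$. From now on $B$ ranges over the blocks of all four rows.

\emph{Construction of an interface.} Consider the profile $X^+(\eta_B)\wedge X^-(\eta'_B)$ at the field $\eta_B$, and the profile $X^+(\eta_B)\vee X^-(\eta_B')$ at the field $\eta'_B$. By Lemma~\ref{lem:profiles}(b), applied on all of $\Omega$, their deficits add up to at most $g_B$. Set
\[
W^-=X^-(\eta)\vee\bigvee_{B:\,\eta_B=\eta}\big(X^+(\eta_B)\wedge X^-(\eta'_B)\big),\qquad
W^+=X^+(\eta)\wedge\bigwedge_{B:\,\eta'_B=\eta}\big(X^+(\eta_B)\vee X^-(\eta'_B)\big).
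\]
These profiles have the boundary conditions $-$ and $+$. Repeated use of Lemma~\ref{lem:profiles}(b) at the field $\eta$ gives
\[
\Delta(W^+\wedge W^-)\le\Delta(W^+)+\Delta(W^-)\le\sum_Bg_B.
\]
By construction, $(W^+-W^-)_+\le(X^+(\eta_B)-X^-(\eta'_B))_+$ for every $B$. Lemma~\ref{lem:profiles}(c), applied to $W^+$ and $W^+\wedge W^-$, now yields
\[
\E T\le2\sum_B\E g_B+C\sum_{\text{bands}}\ \sum_x\E b_x\le Cn^{-1/2}\ell\bar m .
\]
For $x\in I$ we have $\Lambda\subset\Lambda_{7\ell}(x)$, so $\E\,d^\Lambda_x\ge\bar m(7\ell)$. Thus (\ref{eq:step}) follows from Lemma~\ref{lem:AW}. Since $n$ is arbitrary and $\bar m$ is nonincreasing, $\bar m(L)\le C_kL^{-k}$ for every $k$.

\emph{Deterministic coefficients.} The influence $d_0^{\Lambda_L}$ depends only on the coefficients in $\Lambda_{L+R}$. Tile $\Z^2$ with uncoupled copies of this box, and translate the tiling by a uniformly chosen vector of $\Lambda_{L+R}$. The resulting coefficients are stationary. They agree with the given ones in $\Lambda_{L+R}$ with probability at least $|\Lambda_{L+R}|^{-1}$. Hence $m(L)\le|\Lambda_{L+R}|\,C_kL^{-k}$ for every $k$.
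\end{proof}

\subsection{Time variable}\label{sec:time}

Let $P=\Lambda_r(x)$ with $r\ge1$, and let $\tau\ge1$ be an integer. For signs $a$ and $b$, let $\mu^{a,b}_\tau$ be the Ising measure with the couplings of (\ref{eq:weight}) on $P\times\{t\in N^{-1}\Z:|t|<\tau\}$, with the value $a$ on $\partial P$ at all times and the value $b$ on $P\times\{\pm\tau\}$. We measure the memory of the box by
\[
q^a(\tau)=\sum_{y\in P}\big(\mu^{a,+}_\tau(\sigma_{y,0})-\mu^{a,-}_\tau(\sigma_{y,0})\big).
\]

\begin{Lemma}\label{lem:wegner}
For all integers $k,\tau\ge1$ we have $q^a(k\tau)\le q^a(\tau)^k$ and $\E\,q^a(2\tau)\le Cr^4/\tau$.
\end{Lemma}

\begin{proof}
Couple $\mu^{a,+}_{(k+1)\tau}$ and $\mu^{a,-}_{(k+1)\tau}$ monotonically. The times $\pm\tau$ are at distance at least $k\tau$ from the ends of the interval. By monotonicity, the two configurations differ somewhere on $P\times\{\pm\tau\}$ with probability at most $q^a(k\tau)$. Given the spins at these times, the two conditional means of $\sum_y\sigma_{y,0}$ differ by at most $q^a(\tau)$, and they are equal if those spins agree. So $q^a((k+1)\tau)\le q^a(\tau)q^a(k\tau)$.

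For the second bound, let $\mathcal Z^b$ be the partition function of $\mu^{a,b}_\tau$, and put $Y=\sum_{y\in P}(1+|\eta_y|)$. Up to a factor independent of the spins, the transfer matrix over one unit of time is a product of $N$ factors $\exp(N^{-1}\sum_y\Gamma_y\sigma^{(1)}_y)$, interlaced with diagonal factors $\exp(D^a_P/N)$. We have $|D^a_P|\le CY$, and by (\ref{eq:adm}) all entries of $\exp(\sum_y\Gamma_y\sigma^{(1)}_y)$ lie between $\rme^{-C|P|}$ and $\rme^{C|P|}$. All entries of the product therefore lie between $\rme^{-CY}$ and $\rme^{CY}$. Applying this to the first and the last unit of time gives $|\log(\mathcal Z^+/\mathcal Z^-)|\le CY$. On the other hand, by monotonicity,
\[
\sum_{y\in P}\frac{\partial}{\partial\eta_y}\log\frac{\mathcal Z^+}{\mathcal Z^-}=\frac\eps N\sum_{|t|<\tau}\sum_{y\in P}\big(\mu^{a,+}_\tau(\sigma_{y,t})-\mu^{a,-}_\tau(\sigma_{y,t})\big)\ge\eps\tau\,q^a(2\tau).
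\]
Gaussian integration by parts bounds the mean of the left side by $C\,\E Y^2\le Cr^4$.
\end{proof}

\begin{Proposition}\label{prop:linear}
For every $x$ and $r\ge2R$ there is an event $\calR(x,r)$, depending only on the fields in $\Lambda_r(x)$, such that
\[
\PP(\calR(x,r)^c)\le\pi(r):=Cr^4m(r)^{1/4},
\]
and such that on $\calR(x,r)$
\begin{equation}\label{eq:linear}
d^\Omega_x\le\tfrac12\max_{y\in\Lambda_{2r}(x)}d^\Omega_y\qquad\text{for every finite }\Omega\supset\Lambda_{2r}(x).
\end{equation}
\end{Proposition}

\begin{proof}
Let $\tau_0$ be the least even integer with $\tau_0\ge m(r)^{-1/4}$, and let $\tau=\tau_0^2$. We may assume that $\tau_0/r^4$ exceeds a large constant, since otherwise the empty event will do. With $P=\Lambda_r(x)$, define
\[
\calR(x,r)=\big\{q^+(\tau_0)\le\tfrac12,\quad q^-(\tau_0)\le\tfrac12,\quad d^P_x\le\tau_0^{-3}\big\}.
\]
The probability bound follows from Lemma~\ref{lem:wegner} and Markov's inequality.

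Let $\T'=\{t:|t|<\tau\}$ if $\beta>2\tau$, and let $\T'=\T$ otherwise. In the second case, references to the times $\pm\tau$ below are to be omitted. Let $\varphi$ be the conditional expectation of $\sigma_{x,0}$ given all spins outside $P\times\T'$. When $\beta>2\tau$, the number $\mu^a_P(\sigma_{x,0})$ lies between $\mu_\tau^{a,-}(\sigma_{x,0})$ and $\mu_\tau^{a,+}(\sigma_{x,0})$. So in both cases, on $\calR(x,r)$,
\[
\max\varphi-\min\varphi\le d^P_x+q^+(\tau)+q^-(\tau)\le\tau_0^{-3}+2^{1-\tau_0}\le C\tau_0^{-3}.
\]
Put $P'=\Lambda_{r+R}(x)$. Then $\varphi$ depends only on the spins in $P'\times\T'$ and $P'\times\{\pm\tau\}$.

Couple the restrictions of $\mu^+_\Omega$ and $\mu^-_\Omega$ to the complement of $P'\times\T'$ monotonically. Let $k_1$ and $k_2$ be the numbers of disagreements on $\partial P'\times\T'$ and on $P'\times\{\pm\tau\}$. If $k_2=0$, the ratio of the two conditional measures on $P'\times\T'$ lies between $\rme^{-Ck_1/N}$ and $\rme^{Ck_1/N}$, so their total variation distance is at most $Ck_1/N$. In all cases, then, the two conditional means of $\varphi$ differ by at most $C\tau_0^{-3}(k_1/N+k_2)$. The probability of a disagreement at $(y,t)$ is $d^\Omega_y/2$. Averaging over the coupling gives
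\[
d^\Omega_x\le C\tau_0^{-3}\,r^2\tau\max_{y\in\Lambda_{2r}(x)}d^\Omega_y=\frac{Cr^2}{\tau_0}\max_{y\in\Lambda_{2r}(x)}d^\Omega_y,
\]
which implies (\ref{eq:linear}).
\end{proof}

\subsection{Combining the estimates}\label{sec:combine}

By Propositions~\ref{prop:space} and \ref{prop:linear}, $\pi(r)$ decays faster than every power of $r$. Let
\[
\zeta_*=\sup\big\{\zeta\in[0,1):m(L)=\calO(\rme^{-L^\zeta})\big\}.
\]

\begin{Lemma}\label{lem:chain}
There is $c>0$ with the following property. Let $\theta(w)$ be the supremum of $\PP(d^{\Lambda_w}_0>\rme^{-cw})$ over all space-time models with admissible coefficients. Then $\theta(w)=\calO(w^{-k})$ for every $k$, and $\theta(w)=\calO(\rme^{-w^\zeta})$ for every $\zeta\in(0,\zeta_*)$.
\end{Lemma}

\begin{proof}
Let $\rho(x)$ be the least power of two $r\ge2R$ for which $\calR(x,r)$ occurs, with $\rho(x)=\infty$ if there is none. Let $r_0\ge2R$ be a power of two, to be fixed below, and put $c=1/(20r_0)$. We take $w$ large, write $d=d^{\Lambda_w}$, and suppose that $d_0>\rme^{-cw}$.

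Start from $x_0=0$. As long as $2\rho(x_0)+\dots+2\rho(x_i)\le w$, the box $\Lambda_{2\rho(x_i)}(x_i)$ lies in $\Lambda_w$, and we let $x_{i+1}$ maximize $d$ over this box. By (\ref{eq:linear}), $d$ at least doubles at each step. This has two consequences. First,
\begin{equation}\label{eq:separated}
|x_{i'}-x_i|>2\rho(x_i)\qquad\text{whenever }i'\ge i+2 .
\end{equation}
Second, since $d\le2$, the chain has at most $2+2cw$ points. The sum of $\rho$ over all of these points exceeds $w/2$, and the points with $\rho\le r_0$ contribute at most $w/4$ to this sum.

It follows that either $\rho(x)>w$ for some $x\in\Lambda_w$, or there is $r=2^a\in(r_0,w]$ such that at least $w/(8a^2r)$ points of the chain have $\rho=r$. In the second case we keep every other one of these points. By (\ref{eq:separated}) this gives
\[
j=j(r)=\Big\lceil\frac{w}{16a^2r}\Big\rceil
\]
points $y_1,\dots,y_j$ at mutual distances greater than $2r$, with $\sum_i|y_i-y_{i-1}|\le w$, where $y_0=0$. All the events $\calR(y_i,r/2)$ fail.

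For a fixed sequence $(y_i)$ these events are independent. The number of possible sequences is at most
\[
\rme^j\Big(\sum_{z\in\Z^2}\rme^{-j|z|/w}\Big)^j\le(Cw/j)^{2j}\le(Cr^4)^j .
\]
If $r_1$ denotes the power of two in $(w/2,w]$, we conclude that
\begin{equation}\label{eq:theta}
\theta(w)\le|\Lambda_w|\,\pi(r_1)+\sum_{r=2^a\in(r_0,w]}\big(Cr^4\pi(r/2)\big)^{j(r)} .
\end{equation}
Fix $r_0$ so that $Cr^4\pi(r/2)\le\rme^{-1}$ for all $r>r_0$. The terms with $r\le\sqrt w$ are then at most $\exp(-w^{1/3})$, and all the other terms decay faster than every power of $w$. This proves the first assertion.

Now let $0<\zeta<\zeta'<\zeta_*$. Then $Cr^4\pi(r/2)\le\exp(-c_{\zeta'}r^{\zeta'})$ for all $r>r_0$, and $j(r)r^{\zeta'}\ge w^{\zeta'}/(C\log^2w)$ for $r\le w$. Inserting these bounds into (\ref{eq:theta}) proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
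By Lemma~\ref{lem:chain} it suffices to show that $\zeta_*=1$. Suppose that $\zeta_*<1$, so that $1/(2-\zeta_*)>\zeta_*$. If $\zeta_*=0$ put $\zeta=0$, and otherwise take $\zeta\in(0,\zeta_*)$ close to $\zeta_*$. In both cases we can arrange that $\alpha:=1/(2-\zeta)$ lies in $(\zeta_*,1)$.

For large $L$, put $w=\lfloor L^\alpha\rfloor$ and
\[
Y_i=\sum_{x\in\partial\Lambda_{3iw}}d_x^{\Lambda_w(x)},\qquad 1\le i\le L/(4w).
\]
These variables depend on the fields in disjoint annuli, so they are independent. They are bounded by $CL$. By Lemma~\ref{lem:chain}, for large $L$,
\[
\PP(Y_i>CL\rme^{-cw})\le CL\,\theta(w)\le\rme^{-w^\zeta}.
\]
Apply Lemma~\ref{lem:profiles}(c) with $I=\{0\}$, $\Lambda=\Lambda_L$, $U=\Lambda_{3iw}$ and the profiles $X^\pm$. Together with monotonicity, it gives $T\le C\min_iY_i$. By Lemma~\ref{lem:AW},
\[
m(L)\le CL\Big(\rme^{-cw}+\exp\big(-w^\zeta\lfloor L/(4w)\rfloor\big)\Big)\le CL\,\rme^{-cL^\alpha},
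\]
because $1-\alpha(1-\zeta)=\alpha$. Hence $\zeta_*\ge\alpha$, which is a contradiction.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that a Gaussian longitudinal field of any strength gives the two-dimensional transverse-field Ising ferromagnet a finite almost sure correlation length, bounded uniformly in the temperature. The two halves of the proof use different features of the model. The spatial estimate rests on the supermodularity of (\ref{eq:value}), and its constants do not depend on the transverse field. It needs two dimensions in (\ref{eq:f}), where a shift strong enough to move an interface has bounded Gaussian norm, and in the application of Lemma~\ref{lem:AW}. The temporal estimate rests on tunneling, through the bounds on $\Gamma_x$ in (\ref{eq:adm}).

Some questions remain open. The almost sure decay in Theorem~\ref{thm:decay} is exponential, but for the disorder average we obtain only $\rme^{-L^\zeta}$ for every $\zeta<1$. Reaching $\zeta=1$ appears to require joint control of nested resonances, which Lemma~\ref{lem:wegner} does not provide. The uniqueness in Theorem~\ref{thm:ground} concerns limits of finite-volume ground states with classical boundary conditions; we have not classified all ground states in the $C^*$-algebraic sense. Finally, we have not tried to optimize the dependence of $c$ on $\eps$. It would be interesting to determine how the correlation length diverges as $\eps\to0$, especially at the quantum critical point of the clean model.

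\appendix
\section{Notation}\label{app:notation}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Defined in\\
\midrule
$d^\Omega_x$ & Boundary influence at $x$ in the domain $\Omega$ & Equation (\ref{eq:d})\\
$\mu^\omega_\Omega$, $F^\omega_\Omega$, $G_\Omega$ & Space-time measure, free energy, plus--minus difference & Section~\ref{sec:trotter}\\
$m(L)$ & Largest mean influence at distance $L$ & Section~\ref{sec:trotter}\\
$T$ & Surface tension & Before Lemma~\ref{lem:AW}\\
$V_\eta$, $\Delta$ & Value and deficit of a profile & Equation (\ref{eq:value})\\
$X^\pm(\eta)$ & Optimal profiles & Lemma~\ref{lem:profiles}\\
$\kappa(B)$ & Cost of an interface confined to the block $B$ & Equation (\ref{eq:kappa})\\
$f_B$ & Shift of the field on the middle third of $B$ & Equation (\ref{eq:f})\\
$\gamma(B;\eta)$ & Bound on the excess cost of the top and bottom interfaces & Lemma~\ref{lem:tie}\\
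$q^a(\tau)$ & Memory of a box over time $\tau$ & Section~\ref{sec:time}\\
$\calR(x,r)$, $\pi(r)$ & Event implying (\ref{eq:linear}), and bound on its failure & Proposition~\ref{prop:linear}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
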